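\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HOM}{\mathbf{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\rodd}[1]{\mathbb{R}^{0|#1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\app}{\mathrm{app}}

\begin{document}

\title[$L_\infty$-algebroids are 1-jets of Kan simplicial manifolds]{Finite-dimensional $L_\infty$-algebroids are 1-jets\\ of Kan simplicial manifolds}
\author{Claude}
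\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A simplicial manifold $K$ can be probed by mapping into it the nerve of the pair groupoid of $\rodd n$. \v Severa \cite{se} called the space $J^nK$ of these maps the $n$-jet of $K$. His main statement is that all the jets are representable when $K$ is Kan and truncated. The 1-jet is then a differential graded (dg) manifold, also known as an $L_\infty$-algebroid. We shall remove both hypotheses, prove the converse, and determine how much of $K$ the jets remember.
\begin{enumerate}
\item All jets of any simplicial supermanifold are computed explicitly. They are finite-dimensional exactly when the tangent complex is bounded (Theorem \ref{thm:jets}).
\item Every dg supermanifold is the 1-jet of a germ of a simplicial supermanifold, the germ is unique up to isomorphism, and every morphism of 1-jets integrates. In fact $J^1$ is an equivalence of simplicial categories (Theorems \ref{thm:II}, \ref{thm:map} and \ref{thm:III}).
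\item Every finite-dimensional dg supermanifold is isomorphic to the 1-jet of a truncated \emph{Kan} simplicial supermanifold, which is Hausdorff and of constant finite dimension in each degree (Theorem \ref{thm:Kan}).
\item The approximations of $K$ defined by its jets stabilize exactly when the tangent complex vanishes above degree 1 (Theorem \ref{thm:app}).
\end{enumerate}
The finiteness assumption in (3) is used in the proof: if there are coordinates in infinitely many degrees, we obtain only the germ.

The idea is to replace a simplicial manifold by a sequence of dg manifolds, the 1-jets of its slices. Each of them is contracted by an Euler-like vector field, and so can be built from its predecessors by solving an ordinary differential equation. For (3) we then fill horns one at a time, without changing any dimension.

The first complete proof of representability for $n=1$ is due to Li, Ryvkin, Wessel and Zhu \cite{lrwz}. They also point out a gap in the argument of \cite{li}, where an adaptation to all $n$ was suggested. Still for $n=1$, Dorsch \cite{do,do2} and Cabrera and del Hoyo \cite{cdh} removed the Kan condition.

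In the opposite direction, Getzler \cite{ge} integrated nilpotent $L_\infty$-algebras, and Henriques \cite{he} integrated general ones to simplicial Banach manifolds. Rogers and Wolfson \cite{rw} found finite-dimensional models of the latter. Their theorem allows unbounded degrees, but the base has to be a point; they announce a comparison with differentiation and a Lie~II theorem in that setting. Over a general base, \v Severa and \v Sira\v n \cite{ss} obtained a Banach integration, and finite-dimensional local pieces that glue up to coherent homotopy. Lie algebroids were integrated to stacky groupoids by Tseng and Zhu \cite{tz}. For singular foliations, Laurent-Gengoux and Louis \cite{ll} constructed finite-dimensional Kan objects that satisfy only a part of the simplicial identities. Finite-dimensional integration of general higher algebroids is listed among the open directions in \cite{cdh}. For formal and derived counterparts of (2) see \cite{pr,nu}.

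Several of our tools are borrowed. Our coordinates are the frames of \cite{cdh}, which have a formal precursor in \cite{pr}. Slices (d\'ecalage) are the usual tool of van Est theory, Euler-like vector fields come from \cite{blm}, and for Lie algebroids the local construction is close to \cite{cms}. Free filling of horns in simplicial manifolds was studied by Zhu \cite{zh}, who obtained a weakened Kan condition. Our way of keeping the dimensions small imitates minimal Kan complexes, as does \cite{rw}.

\section{Introductory example - exponential coordinates}

Let $\mathfrak g$ be a Lie algebra and $\alpha$ the coordinate on $\mathfrak g[1]$, so that $Q\alpha=-[\alpha,\alpha]/2$. Adjoin a $\mathfrak g$-valued coordinate $a$ of degree 0 and its differential $b=Qa$. Define a vector field $\iota$ of degree $-1$ by $\iota\alpha=\iota b=a$. Then $E=[Q,\iota]$ acts by
\[
Ea=a,\qquad Eb=b,\qquad E\alpha=b-[a,\alpha].
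\]
The only $E$-invariant function that equals $\alpha$ at $a=b=0$ is
\[
e^{\ad_a}\alpha-\frac{e^{\ad_a}-1}{\ad_a}\,b .
\]
Its zero set is $Q$-invariant, since $E$ commutes with $Q$. This zero set is the graph of the Maurer-Cartan form $\alpha=e^{-a}de^a$, from which the local group can be recovered.

In Section \ref{sec:III} we repeat this step once for each simplicial degree. The first step produces the edges, the second one the triangles, and so on.

\section{Notation}

Supermanifolds are smooth, Hausdorff, second countable and of constant finite dimension. A \emph{germ} is a supermanifold with a closed set of \emph{marked points}. A morphism of germs is a germ, along this set, of a map preserving marked points. Formulas with points refer to points parametrized by an arbitrary supermanifold or germ.

A \emph{local simplicial supermanifold} is a simplicial object $K$ in germs, whose marked points are precisely the totally degenerate simplices. Any simplicial supermanifold gives one. We put $M=K_0$ and
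\[
N_j=TK_j|_M\big/\text{degenerate vectors}.
\]
These vector bundles form the \emph{tangent complex} of $K$. The space of $j$-th horns of dimension $k$ is $K_{k,j}=\Hom(\Lambda^k_j,K)$. As in \cite{se}, $K$ is \emph{Kan} if all horn maps $K_k\to K_{k,j}$ are surjective submersions, and \emph{$r$-truncated} if they are isomorphisms for $k\ge r$.

The nerve of the pair groupoid of $S$ is $\E S$, with $(\E S)_k=S^{k+1}$. The $n$-jet is the presheaf
\[
J^nK=\HOM(\E\rodd n,K),
\]
with its action of $\HOM(\rodd n,\rodd n)$. It depends only on the germ of $K$. We write $D=\rodd1$.

A \emph{dg supermanifold} is a non-negatively graded supermanifold, with finitely many coordinates in each degree, and with an odd vector field $Q$ of degree 1 such that $Q^2=0$. As a graded supermanifold it is (non-canonically) the total space of a bundle $\bigoplus_{j\ge1}N_j[j]$ over its degree 0 part. The flow of $Q$ for an odd time $\beta$ is denoted $\tau_\beta$, so that $f\circ\tau_\beta=f+\beta\,Qf$. If one starts with ordinary manifolds, then in all our constructions the parity is given by the degree, and the prefix ``super'' can be dropped.

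A \emph{local} dg supermanifold is a germ along a closed subset of the degree 0 part. Its functions are finite sums of germs of homogeneous functions, so neighbourhoods may shrink as the degree grows. Flows and the implicit function theorem are always applied to the coordinates of degree $\le r$, for each $r$. Vector fields are applied to bundle-valued functions using local trivializations. For a vector field of degree $-1$ the trivialization does not matter, as such a field kills all functions of degree 0.

\section{Reminder on Euler-like vector fields}

Let $\U$ be a local dg supermanifold and $\Sigma\subset\U$ a graded submanifold containing the marked points. An odd vector field $\iota$ of degree $-1$ with $\iota^2=0$ will be called a \emph{contraction} if $\Sigma$ is locally given by homogeneous equations $y^a=0$, such that the functions $y^a,Qy^a$ are part of a coordinate system and
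\begin{equation}\label{eq:contr}
\iota f\in(y)\ \text{ for all }f,\qquad \iota y^a=0,\qquad \iota Qy^a-y^a\in(y)^2 .
\end{equation}
We then put $B=\{y=Qy=0\}$ and $E=[Q,\iota]$. The following lemma is a version of the linearization theorem of \cite{blm}.

\begin{lem}\label{lem:euler}
Every function on $B$ has a unique extension to $\U$ killed by $E$. The extension is the pull-back by a retraction $\pi:\U\to B$, which is a dg map and satisfies $\iota\circ\pi^*=0$. Moreover $E$ is tangent to $\Sigma$, and a function on $\Sigma$ that is killed by $E$ and vanishes on $B$ is zero.
\end{lem}

\begin{proof}
Put $\xi=(y,Qy)$. The field $E$ commutes with $Q$ and with $\iota$. By \eqref{eq:contr} it takes values in the ideal $(\xi)$, and $Ey\equiv y$ modulo $(y)^2$. Thus $E$ is tangent to $\Sigma$, and $EQy=QEy\equiv Qy$ modulo $(\xi)^2$. In coordinates $(x,\xi)$ we therefore have
\[
E=\xi\,\partial/\partial\xi+R,\qquad Rx\in(\xi),\quad R\xi\in(\xi)^2 .
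\]
Let $\lambda_t$ be the multiplication of $\xi$ by $t$, and $\kappa_t$ the flow of $E$ for time $\log t$. Then $\lambda_t^{-1}\kappa_t$ is the flow, starting at $t=1$, of the time-dependent field $t^{-1}\lambda_t^*R$. This field is smooth up to $t=0$ and vanishes on $B$. Hence, near the marked points, $\kappa_t$ exists and is smooth for $t\in[0,1]$, and $\pi=\kappa_0$ is a retraction to $B$.

Since $\pi\kappa_t=\pi$, we have $E\pi^*=0$. Conversely, $Ef=0$ implies $f=\kappa_t^*f=\pi^*f$, both on $\U$ and on $\Sigma$. This uniqueness also shows that the local retractions glue. Finally, $Q\pi^*f$ and $\iota\pi^*f$ are killed by $E$, and they restrict on $B$ to $Qf$ and $0$.
\end{proof}

\section{Jets of simplicial manifolds}

Let $K$ be a local simplicial supermanifold. A function $u$ on $K_j$ can be \emph{normalized} by making the replacements
\begin{equation}\label{eq:norm}
u\mapsto u-u\circ s_id_{i+1},\qquad i=0,1,\dots,j-1,
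\end{equation}
in this order. The $i$-th step makes $u$ vanish on the image of $s_i$. It preserves vanishing on the image of $s_l$ for $l<i$, because $s_id_{i+1}s_l=s_ls_{i-1}d_i$. So the result vanishes on all degenerate simplices, and a function that already has this property is unchanged. The operators $s_id_{i+1}$ fix the vertex 0, so $u$ may take values in a bundle pulled back from this vertex.

For $j\ge1$ choose a map $u_j:K_j\to N_j$ over the vertex 0 that vanishes on $M$ and whose derivative along $M$ is the quotient map. Normalize it; this does not change the derivative. For a $k$-simplex $\sigma$ let $\sigma_I$ be its face with vertices $I$. The map
\begin{equation}\label{eq:frame}
K_k\to\bigoplus_{\emptyset\ne I\subset\{1,\dots,k\}}N_{|I|},\qquad
\sigma\mapsto\big(u_{|I|}(\sigma_{0\cup I})\big)_I
\end{equation}
is an isomorphism of germs. Indeed, by the Dold-Kan correspondence a vector in $TK_k|_M$ is a chain map from the normalized chains of $\Delta[k]$ to the tangent complex. Such a chain map is freely determined by its values on the faces containing 0, so the derivative of \eqref{eq:frame} is invertible.

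Any family of normalized maps $u_j$ for which \eqref{eq:frame} is invertible will be called a \emph{frame}, after \cite{cdh}. In a frame, all simplicial operators except $d_0$ just copy coordinates or set them to zero.

For $p\ge-1$ let $A=\E\rodd n\star\Delta[p]$ be the join. Its simplices are strings $(\theta_0,\dots,\theta_r;i_0,\dots,i_s)$ with $\theta_a\in\rodd n$ and $0\le i_0\le\dots\le i_s\le p$, where one of the two parts may be empty. For $p=-1$ we have $A=\E\rodd n$. Let $0\sigma$ denote the string $\sigma$ with $0\in\rodd n$ put in front.

\begin{lem}\label{lem:cone}
A simplicial map $g:A\to K$ is determined by the point $x=g(0)\in M$ and by the maps
\[
\tilde u_j:A_{j-1}\to N_{j}|_x,\qquad\tilde u_j(\sigma)=u_j(g(0\sigma)).
\]
These are arbitrary, except that $\tilde u_j(\sigma)$ has to vanish when $0\sigma$ is degenerate.
\end{lem}

\begin{proof}
The data determine $g(0\sigma)$ by \eqref{eq:frame}, and $g(\sigma)=d_0g(0\sigma)$. Conversely, given the data and $\sigma\in A_k$, $k\ge-1$, let $h(\sigma)\in K_{k+1}$ be the simplex over $x$ whose coordinates are the values of $\tilde u$ on the faces of $\sigma$. Then
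\[
d_{i+1}h(\sigma)=h(d_i\sigma),\qquad s_{i+1}h(\sigma)=h(s_i\sigma),\qquad h(0\sigma)=s_0h(\sigma).
\]
Hence $g=d_0h$ is simplicial and $g(0\sigma)=h(\sigma)$.
\end{proof}

\begin{thm}\label{thm:jets}
Let $K$ be any simplicial supermanifold, let $n\ge1$, and let $\mathfrak m$ be the space of functions on $\rodd n$ vanishing at $0$. A frame identifies $J^nK$ with the total space of the bundle
\[
\prod_{j\ge1}\mathfrak m^{\otimes j}\otimes N_j\to M .
\]
In particular, $J^nK$ is represented by a supermanifold iff only finitely many $N_j$ are non-zero.
\end{thm}

\begin{proof}
Use Lemma \ref{lem:cone} with $p=-1$. In the variables $\theta_1,\theta_2-\theta_1,\dots,\theta_j-\theta_{j-1}$, the condition on $\tilde u_j(\theta_1,\dots,\theta_j)$ says that it vanishes when any one variable does. Such functions form $\mathfrak m^{\otimes j}$. Every finite subproduct is a retract of $J^nK$, which gives the ``only if'' part.
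\end{proof}

\section{Resolutions}\label{sec:res}

For $p\ge-1$ put
\[
\W^p(K)=\HOM(\E D\star\Delta[p],K),
\]
so that $\W^{-1}(K)=J^1K$. By Lemma \ref{lem:cone} this space has coordinates $x\in M$ and $w_I^r\in N_{r+|I|}[r]$, where $I\subset[p]$, $r\ge0$ and $(r,I)\ne(0,\emptyset)$. They are defined by
\begin{equation}\label{eq:w}
u_{r+|I|}\big(g(0,\theta_1,\dots,\theta_r;I)\big)=(-1)^r\theta_1\cdots\theta_r\,w_I^r(g).
\end{equation}
The scalings of $D$ give $w^r_I$ the degree $r$, and the translations $(\tau_\beta g)(\theta_0,\dots)=g(\theta_0+\beta,\dots)$ give a differential $Q$. By \eqref{eq:w}, $Qw^r_I$ depends smoothly on the coordinates of degree $\le r+1$. So $\W^p(K)$ is a local dg supermanifold, marked along $w=0$.

An order-preserving map $\alpha:[q]\to[p]$ induces a dg map $\alpha^*:\W^p\to\W^q$. There is also a graded map $s_{-1}:\W^{p-1}\to\W^p$, induced by sending the vertex $0$ of $\Delta[p]$ to $0\in D$, and $i>0$ to $i-1$. These maps preserve $x$, and
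\begin{equation}\label{eq:ops}
w_I(\alpha^*g)=\begin{cases}w_{\alpha(I)}(g)&\alpha|_I\text{ injective}\\0&\text{otherwise,}\end{cases}
\qquad
w_I(s_{-1}g)=\begin{cases}w_{I-1}(g)&0\notin I\\0&0\in I.\end{cases}
\end{equation}
The simplicial identities hold with the index $-1$ included; in particular $d_0s_{-1}=\id$. Let $\Sigma^p\subset\W^p$ be the image of $s_{-1}$, given by $w_I=0$ for $0\in I$.

We now forget $K$. Given bundles $N_j\to M$, let $\W^p$ be the graded germs with the above coordinates and with the operators \eqref{eq:ops}. A \emph{resolution} is a choice of a differential $Q$ on each $\W^p$, such that
\begin{itemize}
\item[(R1)] the maps $d_i$ and $s_i$, $i\ge0$, are dg maps;
\item[(R2)] on $\Sigma^p$ we have $Qw^r_{0\cup I}=w_I^{r+1}$ whenever $0\notin I$.
\end{itemize}
A morphism of resolutions is a sequence of dg maps commuting with all $d_i$ and $s_i$, including $s_{-1}$.

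The spaces $\W^p(K)$ form a resolution. To check (R2), notice that
\[
(\tau_\beta s_{-1}g)(0,\theta_1,\dots,\theta_r;0\cup I)=(\tau_\beta g)(0,\theta_1,\dots,\theta_r,-\beta;I-1).
\]
By \eqref{eq:w} this gives $w^r_{0\cup I}(\tau_\beta s_{-1}g)=\beta\,w^{r+1}_{I-1}(g)$, as required.

On any resolution, for $p\ge0$, define $\iota$ by
\begin{equation}\label{eq:iota}
\iota w_I^{r+1}=w^r_{0\cup I},\qquad\iota w^r_{0\cup I}=0\qquad(0\notin I).
\end{equation}
By (R2) it is a contraction, with $y=(w_I^r)_{0\in I}$. By \eqref{eq:ops} it commutes with the degeneracies $s_i$, $i\ge0$. The submanifold $B^p=\{y=Qy=0\}$ is the degree 0 part of $\Sigma^p$.

\begin{prop}\label{prop:res}
A resolution $\W$ determines, functorially, a local simplicial supermanifold $K$ and a dg isomorphism $\gamma:\W^{-1}\to J^1K$. Applied to $\W(K)$, this construction returns $K$ and the identity. Morphisms $K\to L$ correspond bijectively to morphisms $\W(K)\to\W(L)$.
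\end{prop}

\begin{proof}
Let $K_k$ be the degree 0 part of $\W^{k-1}$. The map $s_{-1}$ restricts to an isomorphism $e:K_p\to B^p$, so Lemma \ref{lem:euler} gives a $Q$-invariant map $\pi:\W^p\to K_p$ with $\pi e=\id$. A $Q$-invariant function of degree 0 is killed by $E$. Hence a $Q$-invariant map from $\W^p$ to an ungraded germ is determined by its composition with $e$.

Let $d^K_{i+1}$ and $s^K_{i+1}$ be the restrictions of $d_i$ and $s_i$ (including $s_0^K=s_{-1}$), and let $d_0^K$ be the restriction of $\pi$. We have $d_ie=ed_i^K$ for $i\ge1$ and $s_ie=es_i^K$ for $i\ge0$, while $d_0e$ is the inclusion $K_p\subset\W^{p-1}$. Composing with $e$, we therefore find
\[
\pi d_i=d_i^K\pi,\qquad\pi s_i=s_i^K\pi\qquad(i\ge0).
\]
In degree 0 these equations, together with $\pi e=\id$, are the simplicial identities involving $d_0^K$. The remaining identities follow from \eqref{eq:ops}. So $K$ is a local simplicial supermanifold, with the frame $u_k=w^0_{[k-1]}$. A morphism of resolutions commutes with $\pi$, as one sees by composing with $e$, and so it induces a simplicial map.

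For $\theta\in D$ put $s^\theta=\tau_{-\theta}s_{-1}\tau_\theta$. By (R1), $s^\theta$ satisfies the same simplicial identities as $s_{-1}$. Hence, for $g\in\W^{-1}$,
\[
\gamma(g)(\theta_0,\dots,\theta_k)=\pi\,s^{\theta_0}\cdots s^{\theta_k}g
\]
defines a simplicial map $\E D\to K$. Since $s^\theta\tau_\beta=\tau_\beta s^{\theta+\beta}$ and $\pi\tau_\beta=\pi$, the map $\gamma$ commutes with $Q$. By (R2),
\[
w^r_{0\cup I}(s^\theta h)=-\theta\,w^{r+1}_{I-1}(h)\qquad(0\notin I).
\]
As $\pi s_{-1}$ is the projection to the degree 0 part, we get
\[
u_r\big(\gamma(g)(0,\theta_1,\dots,\theta_r)\big)=w^0_{[r-1]}(s^{\theta_1}\cdots s^{\theta_r}g)=(-1)^r\theta_1\cdots\theta_r\,w^r_\emptyset(g).
\]
Comparing with \eqref{eq:w}, we see that $\gamma$ is the identity in coordinates.

For $\W(K)$ the map $\pi$ is the restriction to $\Delta[p]$, because this restriction is $Q$-invariant and left inverse to $e$. Consequently
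\[
g(\theta_0,\dots,\theta_r;[p])=\pi\,s^{\theta_0}\cdots s^{\theta_r}g\qquad\text{for }g\in\W^p(K).
\]
So we recover $K$, and $\gamma=\id$. The same formula shows that a morphism $\W(K)\to\W(L)$ is the composition with the simplicial map it induces.
\end{proof}

Let $\M^p$ be the quotient of $\W^p$ obtained by omitting the coordinates $w^r_{[p]}$. A map to $\M^p$ is the same as a compatible family of $p+1$ faces, i.e.\ of maps to $\W^{p-1}$. In particular $\M^p$ carries a differential, which is determined by the differentials on $\W^q$, $q<p$.

\section{Integration of morphisms}

\begin{lem}\label{lem:lift}
Let $\W$ be a resolution and $p\ge0$. Let $\U\to\W^p$ be a dg map which, as a graded map, is the germ along the zero section of a non-negatively graded vector bundle pulled back from $M$. Let $\zeta$ be a graded section vanishing on $\Sigma^p$. Then there is a unique dg section $s$ such that
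\[
s|_{B^p}=0,\qquad\iota s=\iota\zeta .
\]
This section vanishes on $\Sigma^p$.
\end{lem}

\begin{proof}
Let $v$ be the fibre coordinates. Extend $\iota$ to $\U$ by $\iota v=\iota\zeta$. It is a contraction with the same $y$, and Lemma \ref{lem:euler} gives a retraction $\pi:\U\to\U|_{B^p}$. The zero section of $\U|_{B^p}$ is $Q$-invariant, since all coordinates of positive degree on $\U|_{B^p}$ are among the $v$'s. Its preimage $\{\pi^*v=0\}$ is thus invariant under $Q$ and $\iota$. As $\pi^*v\equiv v$ modulo $(y,Qy)$, this preimage is the graph of a section $s$, and $s$ has the required properties.

Conversely, any such section $s$ commutes with $Q$ and $\iota$. So $s^*\pi^*v$ is killed by $E$ and vanishes on $B^p$, hence it is zero. This proves uniqueness.

Finally, $E(s-\zeta)=\iota Q(s-\zeta)$ vanishes on $\Sigma^p$, and $s-\zeta$ vanishes on $B^p$. By Lemma \ref{lem:euler}, $s=\zeta=0$ on $\Sigma^p$.
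\end{proof}

\begin{thm}\label{thm:II}
Let $K,L$ be local simplicial supermanifolds and $\varphi:J^1K\to J^1L$ a dg map. The morphisms $f:K\to L$ with $J^1f=\varphi$ are parametrized by a vector space; in particular they exist. The morphism $f$ is unique if $N_j(L)=0$ for $j\ge2$. If $\varphi$ is invertible then so is every such $f$.
\end{thm}

\begin{proof}
Choose frames, and use primes for the objects belonging to $L$. By Proposition \ref{prop:res} we are looking for morphisms $(F_p):\W\to\W'$ with $F_{-1}=\varphi$. Let $\mathcal Z^p$ be the vector space of graded sections of $\bigoplus_r\varphi_0^*N'_{r+p+1}[r]$ over $\W^p$ that vanish on the images of $s_{-1},\dots,s_{p-1}$. For any morphism we have $w'_{[p]}\circ F_p\in\mathcal Z^p$. We claim that
\begin{equation}\label{eq:gauge}
(F_p)\mapsto\big(\iota(w'_{[p]}\circ F_p)\big)_{p\ge0}\in\prod_{p\ge0}\iota\mathcal Z^p
\end{equation}
is a bijection.

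Suppose that $F_q$ is known for $q<p$, and let $\zeta\in\mathcal Z^p$. The maps $F_{p-1}d_i$ form a dg map $\W^p\to\M'^p$. Put $\U=\W^p\times_{\M'^p}\W'^p$. The dg maps $F_p$ commuting with the faces are the dg sections of $\U$. Lemma \ref{lem:lift} gives exactly one of them for which $s=w'_{[p]}\circ F_p$ vanishes on $B^p$ and $\iota s=\iota\zeta$.

It remains to show that $F_ps_i=s_iF_{p-1}$. The two sides have the same faces, by induction, and $w'_{[p]}$ vanishes on the right-hand side. So we need $s\circ s_i=0$. For $i=-1$ this is the last statement of the lemma. For $i\ge0$, the map $s_i$ commutes with $Q$ and $\iota$ and sends $B^{p-1}$ to $B^p$. Thus $s\circ s_i$ is a dg section of $s_i^*\U$ that is killed by $\iota$ and vanishes on $B^{p-1}$. The zero section is another one, since it corresponds to the dg map $s_iF_{p-1}$. They coincide by uniqueness, and the claim is proved.

If $N'_j=0$ for $j\ge2$, only the component with $r=p=0$ occurs in $\mathcal Z^p$, and $\iota$ kills it. So $f$ is unique.

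Finally, evaluate \eqref{eq:w} at a point of $J^1K$ where only $w^j_\emptyset$ is non-zero. This shows that the linear part of $J^1f$ in degree $j$ is the map $N_j\to N'_j$ induced by $f$. If $\varphi$ is invertible, then so are $f_0$ and these linear parts. By Dold-Kan, each $f_k$ then has invertible derivative along $M$.
\end{proof}

\begin{cor}\label{cor:iso}
If $J^1K\cong J^1L$ then the germs of $K$ and $L$ are isomorphic. In particular $J^nK\cong J^nL$, equivariantly and simultaneously for all $n$.
\end{cor}

The non-uniqueness in Theorem \ref{thm:II} disappears up to homotopy. Let $\Aff^n=\{t\in\mathbb R^{n+1};\ \sum t_i=1\}$. Local simplicial supermanifolds and dg supermanifolds form simplicial categories, with
\[
\Map(K,L)_n=\Hom(K\times\E\Aff^n,L),\qquad\Map(X,Y)_n=\Hom(X\times T[1]\Aff^n,Y).
\]
Here $\E\Aff^n$ is taken as a germ along the diagonal, and $J^1\E\Aff^n=T[1]\Aff^n$.

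\begin{thm}\label{thm:map}
The map $\Map(K,L)\to\Map(J^1K,J^1L)$ is a trivial Kan fibration.
\end{thm}

\begin{proof}
We are given a dg map $\varphi$ over $\Aff^n$ and compatible integrations $f^i$ of its restrictions to the faces $t_i=0$. We have to extend them. Frame $\E\Aff^n$ by the difference of the endpoints of an edge, and use the product frames. Then the inclusions of the faces induce maps of resolutions that commute with $\iota$.

The sections $\zeta_p^i=w'_{[p]}\circ\W^p(f^i)$ are defined on submanifolds of $\W^p(K\times\E\Aff^n)$ and agree on the intersections. Near any marked point, those of these submanifolds that pass through it are given by the vanishing of disjoint groups of coordinates. So the $\zeta^i_p$ have a common local extension, by inclusion-exclusion, and a global one, by a partition of unity. Normalize the extension as in \eqref{eq:norm}, with the index running from $-1$ to $p-1$. This does not change it on the faces, and we get $\zeta_p\in\mathcal Z^p$.

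Let $f$ correspond to $(\iota\zeta_p)$ under \eqref{eq:gauge}. Its restriction to the $i$-th face corresponds to $(\iota\zeta_p^i)$, and so it is $f^i$.
\end{proof}

\section{Integration of differential graded manifolds}\label{sec:III}

\begin{thm}\label{thm:III}
Every dg supermanifold $X$ is isomorphic to the 1-jet of a local simplicial supermanifold. Together with Theorem \ref{thm:map}, this makes $J^1$ a Dwyer-Kan equivalence of simplicial categories.
\end{thm}

\begin{proof}
Choose a splitting $X\cong\bigoplus N_j[j]$ and connections $\nabla$ on the bundles $N_j$. By Proposition \ref{prop:res} it is enough to construct a resolution with $\W^{-1}=X$. Suppose that $Q$ is defined on $\W^q$ for $q<p$, and that (R1) and (R2) hold in this range. Then $Q$ is defined on $\M^p$. Write
\[
a^r=w^r_{[p]},\qquad z^{r+1}=w^{r+1}_{\{1,\dots,p\}}\qquad(r\ge0).
\]
Adjoin to $\M^p$ the coordinates $a$ and their differentials, i.e.\ put
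\[
\U=\M^p\times_{T[1]M}T[1]\Big(\bigoplus_rN_{r+p+1}[r]\Big).
\]
As a graded germ, $\U$ is $\W^p$ with additional coordinates $b=\nabla_Qa$. In a local trivialization, $b-Qa$ is linear in $a$.

Extend \eqref{eq:iota} to $\U$ by $\iota b=a$. We get a contraction with $y=(w_I)_{0\in I}$. Indeed, for $I\ne[p]$ the conditions follow from (R2) on the faces. For $y=a$ they hold because $b\equiv Qa$ modulo $(a)$. Let $\Sigma$, $B$ and $\pi$ be as in Lemma \ref{lem:euler}. The coordinates of positive degree on $B$ are precisely the $z$'s. Therefore
\[
\mathcal V=\{\pi^*z=0\}\subset\U
\]
is $Q$-invariant.

The field $\iota$ vanishes on $\Sigma$, and $\iota z=\iota b=a$. So on $\Sigma$ we have $Ez=Eb=Qa=b$. The function $z-b$ is thus killed by $E$ on $\Sigma$, and it equals $z$ on $B$. By Lemma \ref{lem:euler},
\begin{equation}\label{eq:zb}
\pi^*z=z-b\qquad\text{on }\Sigma .
\end{equation}
Hence the equations $\pi^*z=0$ can be solved for $b$, i.e.\ the projection $\mathcal V\to\W^p$ is an isomorphism. We use it to define $Q$ on $\W^p$.

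The faces are dg maps, since $\mathcal V\to\M^p$ is one. The only new case of (R2) is $Qa=z$ on $\Sigma^p$, and it follows from \eqref{eq:zb}.

For $0\le i<p$, consider the map $\W^{p-1}\to\U$ given by $s_i$ and by $b=0$. Its $\M^p$-component is a dg map, by the simplicial identities, and it has $a=b=0$. So it is a dg map, and it commutes with $\iota$. The pull-back of $\pi^*z$ is therefore killed by $E$. Having positive degree, it vanishes on $B^{p-1}$, and so it is zero. Our map thus lands in $\mathcal V$, which means that $s_i$ is a dg map.
\end{proof}

We can now state the converse of \v Severa's result.

\begin{thm}\label{thm:Kan}
Let $X$ be a dg supermanifold with coordinates of degrees at most $m$, where $m\ge1$. Then $X\cong J^1Y$ for an $(m+4)$-truncated Kan simplicial supermanifold $Y$, with $Y_0=M$ and
\[
\dim Y_k=\dim M+\sum_{j\ge1}\binom kj\operatorname{rk}N_j .
\]
The 1-jets of truncated Kan simplicial supermanifolds are thus exactly the finite-dimensional dg supermanifolds.
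\end{thm}

We prove it in Appendix \ref{sec:app}, by showing that the germ from Theorem \ref{thm:III} extends to a Kan simplicial supermanifold. If non-Hausdorff spaces are admitted, $Y$ can be made a Lie $(m+1)$-groupoid; see Remark \ref{rem:sharp}.

\section{Approximations}

Let $F$ be the presheaf on surjective submersions that sends $P\to T$ to the set of simplicial maps from the nerve of $P\times_TP\rightrightarrows P$ to $K$. In \cite{se}, $\app_nF$ is obtained by restricting $F$ to the submersions $\rodd n\times T\to T$ and applying the right adjoint of the restriction. We use the following formal properties from there. The presheaves $\app_nF$ and $F$ agree on these submersions, $\app_n\app_1\cong\app_1$ for $n\ge1$, and $\app_1F(P\to T)$ consists of the dg maps from the fibrewise $T[1]P$ to $J^1K$.

The question of when the approximations stabilize was raised, for simplicial manifolds with inverses, in \cite[\S11.2]{se2}.

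\begin{thm}\label{thm:app}
If $N_j=0$ for all $j\ge2$, then $\app_nF\to\app_1F$ is an isomorphism for every $n\ge1$. Otherwise none of the maps $\app_{n+1}F\to\app_nF$ is injective.
\end{thm}

\begin{proof}
In the first case apply Theorem \ref{thm:II} with the source $T\times\E\rodd n$. It says that $F\to\app_1F$ is bijective on the submersions $\rodd n\times T\to T$. Hence $\app_nF\cong\app_n\app_1F\cong\app_1F$.

Now let $\nu$ be a non-zero homogeneous vector of $N_j$ at a point $x$, with $j\ge2$. Use Lemma \ref{lem:cone} to define $g:T\times\E\rodd{n+1}\to K$ by
\[
\tilde u_j(\psi_1,\dots,\psi_j)=\epsilon\prod_{a=1}^j\prod_{i=1}^{n+1}(\psi_a^i-\psi_{a-1}^i)\,\nu,\qquad\psi_0=0,
\]
the other $\tilde u$'s being zero. Here $T$ is a line, with a coordinate $\epsilon$ of the appropriate parity. This $g$ differs from the constant map $x$ in $\app_{n+1}F$.

Substitute $\psi_a=h(\theta_a)$, $a\ge1$, for any family of maps $h:\rodd n\to\rodd{n+1}$. The product then lies in the $(n+1)(j-1)$-th power of the ideal generated by the $n(j-1)$ odd functions $\theta^i_a-\theta^i_{a-1}$, $a\ge2$. This power is zero. So all the pull-backs of $g$ to $\E\rodd n$ are constant, i.e.\ $g$ and $x$ have the same image in $\app_nF$.
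\end{proof}

\section{Examples}

\begin{example}
For $K=K(U(1),2)$ the only non-zero term of the tangent complex is $N_2=\mathbb R$. So $J^nK=\mathfrak m\otimes\mathfrak m$, of total dimension $(2^n-1)^2$. The approximations do not stabilize, as was observed in \cite{se}. Nevertheless, by Corollary \ref{cor:iso}, any simplicial manifold with 1-jet $\mathbb R[2]$ has the same germ as $K$, and hence the same higher jets.
\end{example}

\begin{example}
If $N_j=0$ for $j\ge2$, Theorems \ref{thm:II} and \ref{thm:III} give the classical equivalence between germs of Lie groupoids and Lie algebroids. Remark \ref{rem:sharp} then produces a Lie 2-groupoid with \'etale horn maps in dimension 2, in agreement with \cite{tz}.
\end{example}

\begin{example}
A Courant algebroid $V\to M$ gives a dg manifold with $N_1\cong V$ and $N_2\cong T^*M$. This is therefore the 1-jet of a Kan simplicial manifold with $\dim Y_1=\dim M+\operatorname{rk}V$ and $\dim Y_2=2\dim Y_1$, whatever the Courant algebroid is. We make no claim about integrating the symplectic form.
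\end{example}

\appendix

\section{Proof of Theorem \ref{thm:Kan}}\label{sec:app}

Call a simplicial supermanifold \emph{submersive} if its horn maps are submersions, not necessarily surjective. The definition is recursive, as in \cite{he}. The horn $\Lambda^k_j$ is obtained from a vertex by attaching simplices of dimension $<k$ along horns. So the conditions in dimensions $<k$ make $Y_{k,j}$ a supermanifold, whose dimension is determined by the $\dim Y_l$, $l<k$.

\begin{lem}\label{lem:anod}
Let $Y$ be submersive, and let $A\subset A'$ be finite weakly contractible simplicial sets. Then $\Hom(A',Y)\to\Hom(A,Y)$ is a submersion of supermanifolds (whose dimensions may vary with the component).
\end{lem}

\begin{proof}
Suppose first that $\Hom(A,Y)$ is a supermanifold. By the small object argument, factor the inclusion as a union of horn attachments followed by a Kan fibration. The inclusion is a trivial cofibration, so the fibration has a section under $A$. Since $A'$ is finite, it is therefore a retract, under $A$, of some $A''$ obtained from $A$ by finitely many horn attachments.

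The map $\Hom(A'',Y)\to\Hom(A,Y)$ is a composition of pull-backs of horn maps, hence a submersion. The presheaf $\Hom(A',Y)$ is the image of an idempotent $\rho$ of $\Hom(A'',Y)$. It is a submanifold, since near a fixed point the chart $P\rho+(1-P)(1-\rho)$ turns $\rho$ into its derivative $P$. The restriction $\Hom(A',Y)\to\Hom(A,Y)$ is a retract of a submersion, and so it is a submersion.

To see that $\Hom(A,Y)$ is indeed a supermanifold, apply the above to a vertex of $A$.
\end{proof}

Let $K$ be a local simplicial supermanifold with $J^1K\cong X$, so that $N_j=0$ for $j>m$. Along $M$, the derivatives of its horn maps are the horn maps of the simplicial vector bundle $TK|_M$. These are surjective, with kernels isomorphic to $N_k$. By induction on $k$, the germ $K$ is thus submersive (this is the theorem of \cite{do}), and its horn maps are \'etale for $k>m$.

Put $c=m+2$. A \emph{model} is a $c$-coskeletal submersive simplicial supermanifold $Y$ with $\dim Y_k=\dim K_k$ for $k\le c$.

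\begin{lem}\label{lem:cosk}
Suppose that $Y_0,\dots,Y_c$ are given, with their faces and degeneracies, with submersive horn maps, and with $\dim Y_k=\dim K_k$. Then their coskeleton is a model. Its horn maps are \'etale for $k>m$ and are isomorphisms for $k\ge c+2$.
\end{lem}

\begin{proof}
For $k=c-1$ and $k=c$ the horn maps are \'etale for dimensional reasons. A point of $Y_{c+1}$ is a horn $h\in Y_{c+1,j}$ together with a $c$-simplex $\sigma$ having the boundary prescribed by $h$. If we prescribe only the $0$-th horn of $\sigma$, we get a supermanifold \'etale over $Y_{c+1,j}$. On it, $d_0\sigma$ and the face prescribed by $h$ are two maps to $Y_{c-1}$ with the same boundary. The horn maps of $Y_{c-1}$ are \'etale, so these two maps agree on an open submanifold, which is $Y_{c+1}$. For $k\ge c+2$ a horn contains the whole $c$-skeleton of $\Delta[k]$.
\end{proof}

We shall twice need to turn a finite diagram of germs into a diagram of neighbourhoods. Choose representatives of all the maps, and neighbourhoods $O_\alpha$ on which the maps and their pairwise compositions are defined and satisfy the required identities. Then keep those points of $O_\alpha$ that all the maps of the diagram send to the corresponding $O_{\alpha'}$. The resulting neighbourhoods are preserved by the maps, and can be made arbitrarily small.

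Applying this to $K_0,\dots,K_c$, we get a model. Its germ along $M$ is $K$. For $k\le c$ this holds by construction, and for $k>c$ it follows by induction, since the horn maps of both are \'etale. It remains to fill the horns.

\begin{lem}\label{lem:fill}
Let $Y$ be a model and $h$ a point of $Y_{k,j}$, where $2\le k\le c+1$. By adding new components to $Y_1,\dots,Y_c$ one can enlarge $Y$ to a model in which $h$ has a filler.
\end{lem}

\begin{proof}
Put $J=[k]\setminus\{j\}$. Call a simplex $\alpha:[l]\to[k]$ of $\Delta[k]$ \emph{new} if its image contains $J$, and \emph{old} otherwise. The old simplices form the horn $\Lambda^k_j$. For an old $\alpha$ let $Y_\alpha$ be the germ of $Y_l$ at the point $h(\alpha)$. We want to extend this diagram of pointed germs to the new simplices. We shall do it first with germs $Z_\alpha$ of uncontrolled dimension, and then correct the dimension.

\smallskip
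\emph{Step 1: a large extension.} Let $C$ be the cone over $\Lambda^k_j$, with the apex $*$ placed immediately before $j$ in the ordering of the vertices. Sending $*$ to $j$ gives a retraction $C\to\Lambda^k_j$. For $\alpha:[l]\to[k]$ let $A_\alpha$ be the simplicial set of sequences $(S_0,\dots,S_n)$ of subsets of $[l]$ such that:
\begin{itemize}
\item[(a)] each $\alpha(S_r)$ is either a single vertex or the set $J$, and if we read $J$ as $*$ then these images form a simplex of $C$;
\item[(b)] if $r\le r'$, $s\in S_r$, $s'\in S_{r'}$ and $\alpha(s)=\alpha(s')$, then $s\le s'$.
\end{itemize}
Taking $r=r'$ in (b) shows that $\alpha$ is injective on each $S_r$. The simplices of $A_\alpha$ are chains in a finite poset: order the vertices by their images in $C$, and those with the same image componentwise. So $A_\alpha$ is finite.

An order-preserving map $\beta$ induces $A_{\alpha\beta}\to A_\alpha$, by $S\mapsto\beta(S)$. This is functorial and commutes with the maps to $C$. For a face $I\subset[l]$, it identifies $A_{\alpha|I}$ with the subcomplex of the sequences contained in $I$. If $\alpha$ is old then $A_\alpha=\Delta[l]$.

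Every $A_\alpha$ is weakly contractible. If $\alpha$ is injective, it is a simplex or a cone. If $\alpha(i)=\alpha(i+1)$, it has a deformation retraction $A_\alpha\times\Delta[1]\to A_\alpha$ to $A_{d_{i+1}\alpha}$. This sends $((S_r),(t_r))$ to the sequence in which $i+1$ is replaced by $i$ in those $S_r$ for which $t_r=0$. The union $\bigcup_{i'\ne i}A_{d_{i'}\alpha}$ is weakly contractible as well, because all the intersections of its members are of the form $A_{\alpha|I}$ with $i\in I$.

Let $Z_\alpha$ be the germ of $\Hom(A_\alpha,Y)$ at the point
\[
A_\alpha\to C\to\Lambda^k_j\xrightarrow{\ h\ }Y .
\]
These germs form a diagram over the simplices of $\Delta[k]$, with $Z_\alpha=Y_\alpha$ for old $\alpha$. Write $\Lambda^i_\alpha Z$ for the space of compatible families of all faces but the $i$-th, and $\partial_\alpha Z$ for the presheaf of compatible families of all faces. By Lemma \ref{lem:anod}, the maps $Z_\alpha\to\Lambda^i_\alpha Z$ are submersions.

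\smallskip
\emph{Step 2: linear algebra.} Let $V_\alpha$ be the tangent space of $Z_\alpha$ at its base point, and $R_\alpha\subset V_\alpha$ the common kernel of all the faces. If $d_i\rho=\alpha$, let $G_\alpha\subset R_\alpha$ be the image under $d_i$ of the kernel of $V_\rho\to\Lambda^i_\rho V$.

This subspace does not depend on $(\rho,i)$. Indeed, let $\omega$ be any simplex from which $\alpha$ is obtained by deleting two vertices $a$ and $b$. Consider the vectors of $V_\omega$ whose faces other than $d_a,d_b$ vanish. By horn filling, they map onto each of the two kernels, in $V_{d_a\omega}$ and in $V_{d_b\omega}$. So $d_a\omega$ and $d_b\omega$ give the same $G_\alpha$. If we take for $\omega$ the simplex $\rho$ with the first vertex of $\alpha$ doubled, this compares $(\rho,i)$ with $(s_0\alpha,0)$.

The map $V_\rho\to\Lambda^i_\rho V$ is onto, and the kernel of $\partial_\rho V\to\Lambda^i_\rho V$ is $R_{d_i\rho}$. So the cokernel of $V_\rho\to\partial_\rho V$ is isomorphic to $R_{d_i\rho}/G_{d_i\rho}$, for every $i$. Any $l$-simplex of $\Delta[k]$ can be joined to $(0,\dots,0)$ by a chain in which neighbours are faces of a common $(l+1)$-simplex. Hence
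\[
h_l=\dim R_\alpha/G_\alpha
\]
depends only on $l=\dim\alpha$. (Dimensions are pairs, even and odd, and are compared componentwise.)

\smallskip
\emph{Step 3: correcting the dimension.} By induction on $l\le c$ we extend the diagram $Y_\alpha$ to the new simplices, together with a map of diagrams to $Z$ that is the identity on the old ones. Put
\[
P_\alpha=\partial_\alpha Y\times_{\partial_\alpha Z}Z_\alpha .
\]
We require the following:
\begin{itemize}
\item[(i)] $P_\alpha$ is smooth, and $TY_\alpha\to TP_\alpha/G_\alpha$ is onto;
\item[(ii)] the maps $Y_\alpha\to\Lambda^i_\alpha Y$ are submersions, and $\dim Y_\alpha=\dim K_l$.
\end{itemize}
Tangent spaces are taken at the base points, and $G_\alpha$ lies in $TP_\alpha$ as a space of vectors with zero boundary. For old $\alpha$ we have $P_\alpha=Y_\alpha$, and there is nothing to prove. This includes all the vertices.

Let $l\ge1$, fix $i$, and put $\beta=d_i\alpha$. The germ $P'=\Lambda^i_\alpha Y\times_{\Lambda^i_\alpha Z}Z_\alpha$ is smooth and submerses to $\Lambda^i_\alpha Y$. The $i$-th face gives a map $P'\to P_\beta$, and
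\[
P_\alpha=P'\times_{P_\beta}Y_\beta .
\]
The vectors of $P'$ that are vertical over $\Lambda^i_\alpha Y$ map onto $G_\beta$. By (i) for $\beta$, the fibre product is therefore transverse, and $P_\alpha\to\Lambda^i_\alpha Y$ is a submersion.

The vertical tangent space of this submersion is an extension of the kernel of $TY_\beta\to TP_\beta/G_\beta$ by $R_\alpha$. So $q_\alpha=\dim TP_\alpha/G_\alpha$ satisfies
\[
q_\alpha=\dim K_{l,i}+h_l+\dim K_{l-1}-q_\beta ,
\]
for old and new $\alpha$ alike, and $q_\alpha=h_0$ for the vertices. By induction $q_\alpha$ depends only on $l$. Looking at an old simplex, we conclude that $q_\alpha\le\dim K_l$.

Now let $\alpha$ be new. For each $i$ with $\alpha(i)=\alpha(i+1)$ there is a map $s_i:Y_{d_{i+1}\alpha}\to P_\alpha$; its boundary is dictated by the simplicial identities, and its $Z$-component is the degeneracy of $Z$. These maps satisfy the simplicial identities. Choose $u:P_\alpha\to G_\alpha$, vanishing at the base point, whose derivative is the identity on $G_\alpha$. Normalize it as in \eqref{eq:norm}, using only the indices $i$ just described. Then $u$ vanishes on the images of all the $s_i$. Its derivative on $G_\alpha$ has not changed, because the faces kill $G_\alpha$. So $u^{-1}(0)$ is smooth, of dimension $q_\alpha$, and its tangent space is complementary to $G_\alpha$. Put
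\[
Y_\alpha=u^{-1}(0)\times(\text{a vector superspace of dimension }\dim K_l-q_\alpha).
\]
The faces of $Y_\alpha$ and its map to $Z_\alpha$ come from $P_\alpha$, and the degeneracies take values in $u^{-1}(0)\times\{0\}$. Condition (i) holds by construction. Condition (ii) follows, since $G_\alpha$ lies in the kernels of the submersions $P_\alpha\to\Lambda^i_\alpha Y$.

\smallskip
\emph{Step 4: attaching the new components.} There are finitely many new $\alpha$ with $l\le c$. Replace the germs $Y_\alpha$ by small neighbourhoods preserved by the operators, as explained before the lemma. No shrinking of $Y$ is needed, because the operators never lead from an old simplex to a new one. Add these neighbourhoods to $Y_l$ as new components. If they are small enough, the horn maps are submersions by (ii), and Lemma \ref{lem:cosk} gives a model.

If $k\le c$, the base point of $Y_{\id}$ fills $h$. If $k=c+1$, the base point of $Y_{d_j\id}$ completes $h$ to the boundary of a simplex, i.e.\ to a point of the coskeleton.
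\end{proof}

We can now finish the proof of the theorem. Horn maps are open, so the model given by Lemma \ref{lem:fill} fills a whole neighbourhood of $h$ in $Y_{k,j}$. Countably many such neighbourhoods cover all the horn spaces of $Y$ with $2\le k\le c+1$. Add all the corresponding components at once. The result is again a model, since submersivity at a simplex involves only that simplex and its faces.

Repeat this countably many times and take the union. It is a model, as each $Y_l$, $l\le c$, is a countable disjoint union of supermanifolds of the same dimension. Every horn appears at a finite stage. Horns with $2\le k\le c+1$ are filled at the next stage, those with $k=1$ are filled by degeneracies, and those with $k\ge c+2=m+4$ have unique fillers. So the union is Kan and $(m+4)$-truncated. Its germ along $M$ is still $K$, hence its 1-jet is $X$, and the dimensions are given by \eqref{eq:frame}.

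Conversely, a truncated Kan simplicial supermanifold has a bounded tangent complex, so its 1-jet is finite-dimensional by Theorem \ref{thm:jets}.\qed

\begin{rem}\label{rem:sharp}
Apply to $Y$, stalkwise, the truncation that identifies $(m+1)$-simplices homotopic relative to the boundary (see \cite{he}). The result has unique fillers in dimensions $>m+1$. The homotopies form a pull-back of the horn map of $Y_{m+2}$, so they are \'etale over $Y_{m+1}$. The equivalence relation is thus open in $Y_{m+1}\times_{Y_{m+1,0}}Y_{m+1}$, and the quotient is \'etale over $Y_{m+1,0}$. We obtain a possibly non-Hausdorff Lie $(m+1)$-groupoid with the same 1-jet. One cannot replace $m+1$ by $m$ in general, since there are non-integrable Lie algebroids \cite{am}.
\end{rem}

\end{document}
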